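# Optimal rank bounds for depth-3 identities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saxena and Seshadhri proved that a simple minimal depth-3 identity with $k$ terms of degree $d$ has rank less than $3k^2$ over $\mathbb R$, and less than $3k^2\log_2 2d$ over any field. They asked whether the real bound can be made linear in $k$. We prove that the maximum rank over $\mathbb R$ is exactly $4(k-2)$. Over every field we prove the bound $(k-2)\log_2\frac{4d}{k-2}$ for $d\ge k-2$. We determine the exact maximum for all $k$ and $d$ over $\mathbb Q$, over $\mathbb R$ and in characteristic 2. In characteristic zero we prove that the rank is less than $7(k-2)$. For this we establish a linear high-dimensional Sylvester–Gallai theorem over $\mathbb C$, where the known bounds were exponential.

## 1. Introduction

A *depth-3 identity* over a field $\mathbb F$ is an equation
$$T_1+\dots+T_k=0$$
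in which each $T_i$ is a product of $d\ge1$ nonzero homogeneous linear forms, called *factors*. It is *simple* if no linear form divides every $T_i$. It is *minimal* if no nonempty proper subsum vanishes. Its *rank* is the dimension of the span of all the factors. A simple identity has $k\ge3$.

### Previous results

The following upper bounds were known for the rank of a simple minimal identity.

| Source | Field | Bound |
|---|---|---|
| Dvir–Shpilka [DS] | any | $2^{O(k^2)}(\log d)^{k-2}$ |
| Saxena–Seshadhri [SS1] | any | $O(k^3\log d)$ |
| Kayal–Saraf [KSar] | $\mathbb R$ | $k^{O(k)}$ |
| Saxena–Seshadhri [SS2] | $\mathbb R$ | $3k^2$ |
| Saxena–Seshadhri [SS2] | any | $3k^2\log_2 2d$ |

To my knowledge, the last two have remained the best bounds for general $k$. Over $\mathbb C$, combining [SS2] with the Sylvester–Gallai theorems of [BDWY, DSW1, GK] gives a bound that is independent of $d$ but exponential in $k$.

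The best known real examples have rank $4(k-2)$; see the conclusion of [SS2]. In fixed positive characteristic there are examples of rank $\Omega(k\log d)$ [KSax, SS1].

The proof in [SS2] rests on a subspace of dimension less than $2k^2$, called the *nucleus*. That paper asks whether the real rank bound and the dimension of the nucleus can be reduced to $O(k)$. It also conjectures a linear high-dimensional Sylvester–Gallai bound in characteristic zero. We settle all three.

### New results

Our bounds hold with $k-2$ replaced by a parameter that can be smaller:
$$\rho=\operatorname{trdeg}_{\mathbb F}\mathbb F(T_1/T_k,\dots,T_{k-1}/T_k).$$
These ratios sum to $-1$, so $\rho\le k-2$. A simple identity has $\rho\ge1$. For integers $t,d\ge1$, put
$$R(t,d)=\min_{m\in\mathbb Z_{\ge0}}\Big((m+1)t+\lfloor d/2^m\rfloor\Big).$$
Taking $m=0$ gives $R(t,d)\le t+d$. For $d\ge t$, take $m=\lfloor\log_2(d/t)\rfloor$ and use $x-1\le\log_2x$ on $[1,2]$. This gives $R(t,d)\le t\log_2(4d/t)$.

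**Theorem 1 (rank bounds).** Let $r$ be the rank of a simple minimal identity of degree $d$ over $\mathbb F$.

- (a) Over every field, $r\le R(\rho,d)\le R(k-2,d)$.
- (b) If $\mathbb F\subseteq\mathbb R$, then $r\le4\rho\le4(k-2)$.
- (c) If $\mathbb F$ has characteristic zero, then $r<7\rho\le7(k-2)$.

Let $r_{\mathbb F}(k,d)$ be the maximum rank of a simple minimal identity over $\mathbb F$ with $k$ terms and degree at most $d$.

**Theorem 2 (exact values).** Let $k\ge3$, $d\ge1$ and $t=k-2$.

- (a) If $\mathbb F\subseteq\mathbb R$, then $r_{\mathbb F}(k,d)=\min\{4t,R(t,d)\}$. This equals $4t$ when $d\ge4t$.
- (b) If $\mathbb F$ has characteristic 2, then $r_{\mathbb F}(k,d)=R(t,d)$. The same equality holds over every field when $d\le4t$.
- (c) If $\mathbb F$ has characteristic $p>0$ and $d\ge t$, then
$$t\big(2+\lfloor\log_p(d/t)\rfloor\big)\le r_{\mathbb F}(k,d)\le t\big(2+\log_2(d/t)\big).$$

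The lower bounds come from essentially known constructions. The new content is the upper bounds. The main step is Theorem 4, which gives a nucleus of dimension at most $2\rho$ over every field.

A *claw* (or elementary flat) of a finite set of projective points is a linearly independent subset whose span contains no other point of the set. The *rank* of a point set is the dimension of the vector space it spans. Theorem 1(c) uses the following result.

**Theorem 3 (complex Sylvester–Gallai).** Let $t\ge1$. Every finite set of points of rank at least $5t$ in a complex projective space has a claw of size $t+1$.

Geelen and Kroeker [GK] proved this with $4^t$ in place of $5t$. They conjecture that $3t+1$ suffices, which would be best possible. In the notation of [SS2], Theorem 3 says $\mathrm{SG}_k(\mathbb C,m)\le5k-6$.

These are structural results. Black-box identity testing in time $\operatorname{poly}(n,d^k)$ is already known by a method that avoids rank bounds [SS3], and I claim no improvement in running time.

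### Method and credit

We keep the plan of [SS2]: find a nucleus, then apply a Sylvester–Gallai theorem in the quotient. Each of these steps loses a factor of $k$ in [SS2], and we replace both.

We obtain the nucleus by cutting one fibre of the map $(T_1:\dots:T_k)$ with hyperplanes. For $k=3$ this is related to the multinet property of pencils [FY, PY]. In the quotient we use a Kneser-type argument: a product of curves in a torus grows in dimension unless it has a stabilizer. For set-multilinear identities, the inequality $r\le k-2+d$ already follows from [LP].

The proof of Theorem 3 uses Fujishige's minimum-norm base [Fu] and Barthe's isotropic position [Ba]. Isotropic position has been applied to incidence problems in [DSW2, dBP, KL], and the second-moment estimate on a line appears in [dBP, KL]. The additional idea here is to follow the minimum-norm weights through successive projections.

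## 2. A nucleus of dimension at most $2\rho$

Fix a minimal identity of rank $r$. Let $V$ be the span of its factors. We regard $V$ as the space of all linear forms in $r$ variables.

### Definitions

A subspace of $V$ is *balanced* if all the terms have the same number of factors in it, counted with multiplicity. A subspace $K$ *matches the terms* if $K$ is balanced and $K+\mathbb F\ell$ is balanced for every factor $\ell$. This is the notion of $K$-matching in [SS2].

Suppose $K$ matches the terms. A *node* is a point of $\mathbb P(V/K)$ represented by a factor outside $K$. For each node $\nu$, choose a factor $y_\nu$ representing it. Every factor representing $\nu$ is a scalar multiple of $y_\nu+u$ for some $u\in K$. Hence
$$T_i=A_i\prod_\nu G_{i\nu}. \tag{1}$$
Here $A_i$ is a nonzero scalar times the product of the factors of $T_i$ that lie in $K$. Each $G_{i\nu}$ is a product of $m_\nu\ge1$ forms $y_\nu+u$ with $u\in K$. Neither $m_\nu$ nor $\deg A_i$ depends on $i$.

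A *relation* of a tuple $(f_1,\dots,f_k)$ is a homogeneous polynomial $P$ over $\mathbb F$ with $P(f_1,\dots,f_k)=0$.

**Theorem 4 (nucleus).** For every minimal identity there are a subspace $K\subseteq V$ that matches the terms and an integer $0\le s\le\rho$ such that:

1. $\dim K\le\rho+s$;
2. every term has at least $s$ factors in $K$;
3. $(A_1,\dots,A_k)$ and $(T_1,\dots,T_k)$ have the same relations.

In particular $\dim K\le2(k-2)$, the sum $\sum_iA_i$ is zero, and no nonempty proper subsum of the $A_i$ vanishes.

### Initial forms

Give the elements of a basis of $V$ nonnegative integer weights. For a nonzero polynomial $f$, let $\operatorname{in}(f)$ be its part of lowest weight. Taking the lowest-weight part of $P(f_1,\dots,f_k)$ shows:

> $(*)$ If $f_1,\dots,f_k$ all have the same lowest weight, then every relation of $(f_i)$ is a relation of $(\operatorname{in}f_i)$.

**Lemma 5.** Let $K$ match the terms, let $K\subseteq K'\subseteq V$, and put
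$$B_i=A_i\prod_{\nu:\ y_\nu\in K'}G_{i\nu}.$$
Then every relation of $(T_i)$ is a relation of $(B_i)$.

*Proof.* Extend a basis of $K'$ to a basis of $V$. Give the first vectors weight 1 and the added vectors weight 0. If $y_\nu\notin K'$ and $u\in K$, then $\operatorname{in}(y_\nu+u)=\operatorname{in}(y_\nu)$. So $\operatorname{in}(T_i)=B_iH$, where $H\ne0$ does not depend on $i$. The lowest weight of $T_i$ is $\deg B_i$, which also does not depend on $i$. Apply $(*)$ and cancel the power of $H$. ∎

### A generic fibre

We use three standard facts about varieties over an algebraically closed field.

- Every component of a nonempty fibre of a dominant morphism $X\to Y$ of irreducible varieties has dimension at least $\dim X-\dim Y$.
- If a polynomial does not vanish identically on an irreducible affine variety, every component of its zero set there has codimension one.
- Any two points of an irreducible variety of positive dimension lie on an irreducible curve in it.

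Let $a=(a_1,\dots,a_r)$ be a tuple of new indeterminates, and let $\Omega$ be an algebraic closure of $\mathbb F(a)$. Then $(T_i(a))\in\Omega^k$ has the same relations as $(T_i)$, and no factor vanishes at $a$.

Let $U\subseteq\Omega^r$ be the open set on which no factor vanishes. Consider
$$\varphi=(T_1/T_k,\dots,T_{k-1}/T_k):U\to\Omega^{k-1}.$$
Algebraic independence is unchanged by extension of scalars, so the closure of the image has dimension $\rho$.

The fibre through $a$ contains the punctured line $\Omega^\times a$. Choose an irreducible component of this fibre that contains the punctured line, and let $Z$ be its closure in $\Omega^r$. Then $Z$ contains $0$ and $a$, we have $\dim Z\ge r-\rho$, and
$$T_i(x)\,T_k(a)=T_k(x)\,T_i(a)\qquad(x\in Z,\ 1\le i\le k). \tag{2}$$

For $x\in Z$, let $K(x)\subseteq V$ be the $\mathbb F$-span of the factors that vanish at $x$.

**Lemma 6.** For every $x\in Z$, the subspace $K(x)$ is balanced. If $K(x)$ matches the terms, then every relation of the corresponding tuple $(A_i)$ is a relation of $(T_i)$.

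*Proof.* Take an irreducible curve in $Z$ through $x$ and $a$. Normalize it, and expand the coordinates at a point above $x$. This gives $\gamma\in\Omega[[\varepsilon]]^r$ with $\gamma(0)=x$ and $\ell(\gamma)\neq0$ for every factor $\ell$. By (2),
$$T_i(\gamma)=c(\varepsilon)\,T_i(a)\qquad(1\le i\le k) \tag{3}$$
for one nonzero power series $c$. Let $c_0$ be its lowest nonzero coefficient.

For a factor $\ell$, put $w(\ell)=\operatorname{ord}_\varepsilon\ell(\gamma)$. Thus $w(\ell)>0$ exactly when $\ell\in K(x)$.

Go through the factors in order of nonincreasing $w$, keeping each one that is independent of those already kept. This gives a basis $e_1,\dots,e_r$ of $V$. Every factor $\ell$ is a combination of basis elements $e_j$ with $w(e_j)\ge w(\ell)$. Use this basis as coordinates, and give $e_j$ the weight $w(e_j)$. Let $\xi_j$ be the lowest nonzero coefficient of $e_j(\gamma)$, and put $\xi=(\xi_1,\dots,\xi_r)$.

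The coefficient of $\varepsilon^{w(\ell)}$ in $\ell(\gamma)$ is nonzero. It equals the weight-$w(\ell)$ part of $\ell$ evaluated at $\xi$. That part is therefore nonzero, and so it is $\operatorname{in}(\ell)$. Multiply over the factors of $T_i$ and use (3). We find that every $T_i$ has lowest weight $\operatorname{ord}c$, and that
$$\operatorname{in}(T_i)(\xi)=c_0\,T_i(a). \tag{4}$$

By $(*)$, every relation of $(T_i)$ is a relation of $(\operatorname{in}T_i)$. By (4), the converse holds. In particular, $\sum_i\operatorname{in}(T_i)=0$ and no nonempty proper subsum vanishes.

Let $n_i$ be the number of factors of $T_i$ in $K(x)$. The polynomial $\operatorname{in}(T_i)$ is homogeneous of degree $n_i$ in the variables of positive weight. Hence the $\operatorname{in}(T_i)$ with any one value of $n_i$ sum to zero. So all the $n_i$ are equal, and $K(x)$ is balanced.

Now suppose that $K(x)$ matches the terms. It is spanned by the basis elements of positive weight, so $\operatorname{in}(y_\nu+u)=\operatorname{in}(y_\nu)$ for $u\in K(x)$. By (1), $\operatorname{in}(T_i)=\operatorname{in}(A_i)H$, where $H\neq0$ has weight zero and does not depend on $i$. Thus all the $A_i$ have the same lowest weight. A relation of $(A_i)$ is therefore a relation of $(\operatorname{in}A_i)$, hence of $(\operatorname{in}T_i)$, hence of $(T_i)$. ∎

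### Proof of Theorem 4

We construct irreducible closed sets $Z=Z_0\supset Z_1\supset\cdots$, all containing $0$, with $\dim Z_j=\dim Z-j$.

Given $Z_j$, let $K_j$ be the span of the factors that vanish identically on $Z_j$. Since $Z_j$ is irreducible, it has a point $x$ at which no other factor vanishes. So $K_j=K(x)$, and $K_j$ is balanced by Lemma 6.

If $K_j$ matches the terms, stop. Otherwise choose a factor $\ell$ such that $K_j+\mathbb F\ell$ is not balanced. Then $\ell\notin K_j$. Let $Z_{j+1}$ be an irreducible component of $Z_j\cap\{\ell=0\}$ containing $0$. It has dimension $\dim Z_j-1$.

The space $K_{j+1}$ is balanced, and it contains the unbalanced space $K_j+\mathbb F\ell$. This containment must be strict, so
$$\dim K_{j+1}\ge\dim K_j+2 .$$
On the other hand, $Z_j$ lies in the common zero set of $K_j$, which gives $r-\rho-j\le r-\dim K_j$. Therefore
$$2j\le\dim K_j\le\rho+j .$$

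So the process stops at some index $s\le\rho$. The space $K=K_s$ matches the terms and satisfies (1) of the theorem.

Each step adds a factor of some term to the subspace. By balance, it adds a factor of every term. This proves (2).

Finally, (3) follows from Lemma 6 and from Lemma 5 with $K'=K$. ∎

## 3. The nodes have no large claw

**Proposition 7.** Consider a simple minimal identity. Suppose that $K$ matches the terms and that no nonempty proper subsum of $A_1,\dots,A_k$ vanishes. Then every claw of the set of nodes has size at most $\rho$.

*Proof.* Let $\nu_1,\dots,\nu_n$ be a claw. Write $y_j=y_{\nu_j}$ and $G_{ij}=G_{i\nu_j}$, and let $z$ be a basis of $K$. Then $z,y_1,\dots,y_n$ are independent variables. Their span $K'$ contains $y_\nu$ for no other node $\nu$. By Lemma 5, the polynomials
$$B_i=A_i(z)\prod_{j=1}^nG_{ij}(z,y_j)$$
satisfy every relation of $(T_i)$.

Let $\Lambda$ be an algebraic closure of $\mathbb F(z)$. For fixed $j$, the polynomials $G_{1j},\dots,G_{kj}\in\Lambda[y_j]$ are monic of the same positive degree. They are not all equal, because the identity is simple. Let $\Gamma_j$ be the projective line over $\Lambda$ with their roots removed. The morphism
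$$g_j=(G_{1j}/G_{kj},\dots,G_{kj}/G_{kj}):\Gamma_j\to(\Lambda^\times)^k$$
is nonconstant, its last coordinate is $1$, and $g_j(\infty)=\mathbf 1=(1,\dots,1)$.

Let $Y_j$ be the closure in $(\Lambda^\times)^k$ of the set of coordinatewise products $g_1(\Gamma_1)\cdots g_j(\Gamma_j)$. Each $Y_j$ is irreducible, and
$$\{\mathbf 1\}=Y_0\subseteq Y_1\subseteq\dots\subseteq Y_n .$$
Since $\sum_iB_i=0$, every $\eta\in Y_n$ satisfies $\sum_iA_i\eta_i=0$.

Suppose that $Y_{j-1}=Y_j$ for some $j$. Choose $h\in g_j(\Gamma_j)$ with $h\ne\mathbf 1$. Then $hY_{j-1}\subseteq Y_j=Y_{j-1}$, so $h^m\in Y_{j-1}$ for all $m\ge0$. Consequently
$$\sum_iA_ih_i^m=0\qquad\text{for all }m\ge0.$$
Group the indices by the value of $h_i$ and use the Vandermonde determinant. This gives $\sum_{i:\,h_i=1}A_i=0$. That subsum is nonempty and proper, a contradiction. So all the inclusions are strict, and $\dim Y_n\ge n$.

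The dimension of $Y_n$ is the transcendence degree over $\Lambda$ of the ratios $B_i/B_k$. Any $\rho+1$ of the ratios $T_i/T_k$ satisfy a nonzero polynomial equation over $\mathbb F$. Homogenizing it gives a relation of $(T_i)$, so the corresponding ratios $B_i/B_k$ satisfy the same equation. Hence $\dim Y_n\le\rho$. ∎

In the notation of [SS2], Theorem 4 and Proposition 7 give
$$r\le2(k-2)+\mathrm{SG}_{k-1}(\mathbb F,d)$$
over every field. The corresponding bound in [SS2] is $2k^2+k\cdot\mathrm{SG}_k(\mathbb F,d)$, for $|\mathbb F|>d$.

## 4. Proof of Theorem 1

For the reals we use the following theorem of Bonnice and Edelstein [BE], which rests on Hansen's theorem [Ha]. It is also stated in [SS2] and [GK].

> **Theorem BE.** A finite set of points in a real projective space with no claw of size $t+1$ has rank at most $2t$.

For general fields we use a theorem of Nelson and Norin [NN]. We state it in a convenient form and include their argument.

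**Lemma 8.** Suppose that $N$ projective points over a field have rank $n$ and no claw of size greater than $t$. Then, for every integer $m\ge0$,
$$n\le(m-1)t+\frac{N+t}{2^m}.$$

*Proof.* For $m=0$ this says $n\le N$. Let $m\ge1$. Take an inclusion-maximal claw $X$, of size $\alpha\le t$, and project the other points from the span of $X$.

Every image point has at least two preimages, since a unique preimage would extend $X$ to a larger claw. So the image has at most $(N-\alpha)/2$ points. Its rank is $n-\alpha$.

Given a claw of the image, choose one preimage of each of its points. The projection is injective on the span of the chosen points, so they form a claw of the original set. Thus the image has no claw of size greater than $t$. By induction on $m$,
$$n\le\alpha+(m-2)t+\frac{N-\alpha+2t}{2^m}
=(m-1)t+\frac{N+t}{2^m}-(t-\alpha)(1-2^{-m}).$$
The subtracted term is nonnegative. ∎

Now take $K$ and $s$ from Theorem 4. Suppose there are $N$ nodes, and that they have rank $n$. Then
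$$r=\dim K+n\le\rho+s+n.$$
Each node accounts for at least one factor of $T_1$ outside $K$, so $N\le d-s$. By Proposition 7, the nodes have no claw of size greater than $\rho$.

**(a)** By Lemma 8 and $s\le\rho$, for every $m\ge0$,
$$r\le m\rho+s+\frac{\rho-s}{2^m}+\frac d{2^m}\le(m+1)\rho+\frac d{2^m}.$$
Since $r$ is an integer, $r\le R(\rho,d)$.

**(b)** Theorem BE gives $n\le2\rho$, so $r\le4\rho$.

**(c)** The coordinates of the nodes lie in a finitely generated field of characteristic zero. Such a field embeds in $\mathbb C$, and the embedding preserves the rank of every subset. Theorem 3, proved in the next section, gives $n<5\rho$. So $r<7\rho$. ∎

## 5. Proof of Theorem 3

Let $E$ be a finite set of complex projective points of rank $n$. A *flat* is a subset of $E$ that contains every point of $E$ in its span. We build a claw one point at a time. A system of weights will measure how many points can still extend it.

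### Weights

For a flat $X$, put $\operatorname{rk}_X(A)=\operatorname{rk}(A\cup X)-\operatorname{rk}X$. Write $\mu(A)=\sum_{b\in A}\mu_b$, and define
$$\mathcal B_X=\{\mu\in\mathbb R_{\ge0}^E:\ \mu(A)\le\operatorname{rk}_X(A)\text{ for all }A\subseteq E,\ \ \mu(E)=\operatorname{rk}_X(E)\}.$$
By Edmonds' theorem [Ed], $\mathcal B_X$ is the convex hull of the indicator vectors of the subsets of $E$ that are bases modulo the span of $X$. Let $\mu^X$ be the point of $\mathcal B_X$ that minimizes $\sum_b\mu_b^2$. Call a set $A$ *tight* if $\mu^X(A)=\operatorname{rk}_X(A)$.

**Lemma 9.**

- (a) We have $\mu^X_b=0$ exactly when $b\in X$. For every $\theta\ge0$, the set $A_\theta=\{b:\mu^X_b\le\theta\}$ is a tight flat.
- (b) If $X\subseteq X'$ are flats, then $\mu^{X'}\le\mu^X$ coordinatewise.

*Proof.* Write $\mu=\mu^X$.

(a) The set $E$ is tight. By submodularity, tight sets are closed under unions and intersections. So each $b$ lies in a smallest tight set $C_b$.

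Suppose that $q\in C_b$ and $\mu_q>\mu_b$. No tight set contains $b$ without $q$. We can therefore move a little weight from $q$ to $b$ and stay in $\mathcal B_X$. This decreases the sum of squares, which is impossible. Hence $A_\theta=\bigcup_{b\in A_\theta}C_b$, and this set is tight.

Points of $X$ have weight zero. Tightness of $A_0$ gives $\operatorname{rk}_X(A_0)=0$, so $A_0=X$. Finally, a point outside $A_\theta$ has positive weight. If it lay in the span of the tight set $A_\theta$, adding it to $A_\theta$ would violate a constraint. So $A_\theta$ is a flat.

(b) Write $\mu'=\mu^{X'}$. Fix $\theta\ge0$, and put $A=\{b:\mu_b\le\theta\}$ and $A'=\{b:\mu'_b\le\theta\}$. By (a) and submodularity,
$$\mu(A\setminus A')\ge\operatorname{rk}A-\operatorname{rk}(A\cap A')\ge\operatorname{rk}(A\cup A')-\operatorname{rk}A'\ge\mu'(A\setminus A').$$
But $\mu\le\theta<\mu'$ on $A\setminus A'$. So $A\subseteq A'$ for every $\theta$, which proves (b). ∎

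### Isotropic position

**Lemma 10.** Let $X\ne E$ be a flat, let $\mu=\mu^X$, and let $h=\operatorname{rk}_X(E)$. There are unit vectors $u_b\in\mathbb C^h$, for $b\in E\setminus X$, with the following properties.

- (a) $\sum_b\mu_bu_bu_b^*=I$.
- (b) $\dim\operatorname{span}\{u_b:b\in A\}\le\operatorname{rk}_X(A)$ for all $A\subseteq E\setminus X$.
- (c) If $A\supseteq X$ is a tight flat, $p,q\notin A$, and $\operatorname{rk}(A\cup\{p,q\})=\operatorname{rk}A+1$, then $|\langle u_p,u_q\rangle|=1$.

*Proof.* Represent the points of $E\setminus X$, modulo the span of $X$, by nonzero vectors $v_b\in\mathbb C^h$. For $\tau\in\mathbb R^{E\setminus X}$, put
$$M(\tau)=\sum_be^{\tau_b}v_bv_b^*,\qquad\Phi(\tau)=\log\det M(\tau)-\sum_b\mu_b\tau_b .$$
By the Cauchy–Binet formula, $\det M(\tau)=\sum_Be^{\tau(B)}|\det v_B|^2$, where $B$ runs over the bases. Since $\mu$ is a convex combination of bases, some basis has $\tau(B)\ge\sum_b\mu_b\tau_b$. So $\Phi$ is bounded below.

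It follows that $\nabla\Phi\to0$ along some sequence. For example, take minimizers of $\Phi(\tau)+\delta\sqrt{1+\|\tau\|^2}$ as $\delta\downarrow0$.

The vectors $\tilde v_b=e^{\tau_b/2}M(\tau)^{-1/2}v_b$ satisfy
$$\sum_b\tilde v_b\tilde v_b^*=I,\qquad \frac{\partial\Phi}{\partial\tau_b}=\|\tilde v_b\|^2-\mu_b.$$
Pass to a subsequence along which each $\tilde v_b/\|\tilde v_b\|$ converges, and call the limit $u_b$. This gives (a). It also gives (b), because rank cannot increase in a limit.

For (c), let $W=\operatorname{span}\{u_b:b\in A\setminus X\}$, and let $\pi$ be the orthogonal projection onto $W$. By (a),
$$\dim W=\mu(A)+\sum_{b\notin A}\mu_b\|\pi u_b\|^2 .$$
By (b) and tightness, $\dim W\le\operatorname{rk}_X(A)=\mu(A)$. So $\dim W=\operatorname{rk}_X(A)$, and $u_b\perp W$ for all $b\notin A$. By (b) again, $W$, $u_p$ and $u_q$ span a space of dimension at most $\dim W+1$. Hence $u_p$ and $u_q$ are parallel. ∎

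### Choosing the next point

Fix a flat $X$, and project $E\setminus X$ from the span of $X$. A *class* is a fibre of this projection. A point is *single* if it is alone in its class. Let $S_X$ be the set of single points.

A line in the quotient is *special* if it contains the images of at least three classes. For $p\in S_X$, let $D(p)$ be the set of $b\in S_X\setminus\{p\}$ such that the line through the images of $p$ and $b$ is special.

**Lemma 11.** If $S_X\ne\emptyset$, then some $p\in S_X$ has $\mu^X(D(p))<4$.

*Proof.* Write $\mu=\mu^X$ and $S=S_X$, and take vectors $u_b$ from Lemma 10. We identify a line with the set of points of $E\setminus X$ that project into it.

Let $L$ be a special line containing $m\ge2$ single points. Define the following sums over ordered pairs:
$$P_L=\sum_{\substack{p,b\in S\cap L\\p\ne b}}\mu_p\mu_b,\qquad
Q_L=\sum_{p\in S\cap L}\ \sum_{q\in L\setminus\{p\}}\mu_p\mu_q|\langle u_p,u_q\rangle|^2 .$$
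We claim that $P_L\le4Q_L$. Let $w$ be the largest weight on $L$, so that $P_L\le m(m-1)w^2$. Since the sets $A_\theta$ are flats containing $X$, weights are constant on classes.

*Case 1: every weight on $L$ equals $w$.* By Lemma 10(b), the vectors $u_b$ with $b\in L$ span at most two dimensions. Apply Cauchy–Schwarz to the at most two nonzero eigenvalues of the Gram matrix of any $j$ of them. For those $j$ vectors this gives
$$\sum_{b\ne b'}|\langle u_b,u_{b'}\rangle|^2\ge j^2/2-j. \tag{5}$$
If $m\ge3$, then $Q_L\ge(m^2/2-m)w^2\ge m(m-1)w^2/4$.

If $m=2$, call the single points $p$ and $b$. A third class on $L$ contains two points $q,q'$, and $u_q,u_{q'}$ are parallel by Lemma 10(b). By (5) with $j=3$,
$$Q_L\ge2w^2\big(|\langle u_p,u_b\rangle|^2+|\langle u_p,u_q\rangle|^2+|\langle u_b,u_q\rangle|^2\big)\ge\tfrac32w^2\ge P_L/4 .$$

*Case 2: some class on $L$ has weight $\theta<w$.* A flat that contains $X$ and two classes of $L$ contains all of $L$. So this is the only class on $L$ of weight less than $w$. There are at least two other classes, and all of them have weight $w$. By Lemma 10(c) with $A=A_\theta$, the vectors of their points are all parallel.

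At least $m-1$ single points of $L$ have weight $w$. For each of them, $L$ contains at least $\max\{m-2,1\}\ge m/3$ other points of weight $w$. Hence $Q_L\ge m(m-1)w^2/3$.

This proves the claim. A single point and any other point of $E\setminus X$ lie on exactly one line. Lemma 10(a) gives
$$\sum_{q\ne p}\mu_q|\langle u_p,u_q\rangle|^2=1-\mu_p.$$
Summing the claim over the lines, we obtain
$$\sum_{p\in S}\mu_p\,\mu(D(p))=\sum_LP_L\le4\sum_{p\in S}\mu_p(1-\mu_p)<4\sum_{p\in S}\mu_p .$$
The lemma follows. ∎

### Completing the proof

For a claw $X$, put $\sigma(X)=\mu^X(S_X)$. The empty claw has $\sigma(\emptyset)=n$.

Suppose that $\sigma(X)>0$, and choose $p$ by Lemma 11. Since $p$ is single, $X'=X\cup\{p\}$ is a claw. If $b\in S_X\setminus(D(p)\cup\{p\})$, then the line through the images of $p$ and $b$ carries only these two points. So $b\in S_{X'}$.

By Lemma 9, $\mu^{X'}\le\mu^X$ and $\mu^{X'}_p=0$. The total weight drops by exactly one. Therefore
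$$\sigma(X')\ge\mu^{X'}(S_X\setminus D(p))\ge\mu^X(S_X\setminus D(p))-1>\sigma(X)-5 .$$

If $n\ge5t$, then after $j$ steps, for $1\le j\le t$, we have $\sigma>n-5j\ge0$. So we can take $t+1$ steps, and they produce a claw of size $t+1$. ∎

## 6. Proof of Theorem 2

The upper bounds follow from Theorem 1. For the lower bounds we combine known three-term identities (compare [KSax, PY]) using the gluing operation of [SS1].

**Three-term identities.** Let $I_n$ denote a simple three-term identity of rank $n+2$ and degree $2^n$. Any identity with three nonzero terms is minimal.

- Over every field, $I_0$ is $x+y-(x+y)=0$.
- Over every field, $I_1$ is
$$(x_0-x_1)(x_2-x_3)-(x_0-x_2)(x_1-x_3)+(x_0-x_3)(x_1-x_2)=0 .$$
- In characteristic other than 2, replacing each $x_i$ in $I_1$ by $x_i^2$ gives $I_2$. Its twelve factors $x_i\pm x_j$ are pairwise nonproportional and have rank 4.
- In characteristic $p$, the polynomial $f(u)=\prod_{c\in\mathbb F_p^n}(u+c_1y_1+\dots+c_ny_n)$ is additive in $u$. So $f(z_1)+f(z_2)-f(z_1+z_2)=0$ is a simple identity of rank $n+2$ and degree $p^n$.

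Thus $I_0$, $I_1$ and $I_2$ exist over every field, and every $I_n$ exists in characteristic 2.

**Gluing.** Let $T_1+\dots+T_k=0$ and $P+Q+S=0$ be simple minimal identities in disjoint sets of variables. Then
$$ST_1+\dots+ST_{k-1}-PT_k-QT_k=0$$
has $k+1$ terms. The ranks add, and so do the degrees.

A common factor of the new terms would divide all the $T_i$, or all of $P,Q,S$. So the new identity is simple.

A vanishing subsum containing exactly one of the last two terms would make $P$ or $Q$ proportional to $S$, contrary to simplicity. A subsum containing both or neither is $S$ times a subsum of the $T_i$. So the new identity is minimal.

**Splitting.** Write $T_k=\ell T'$, and replace this term by $vT'+(\ell-v)T'$, where $v$ is a new variable. This adds one term, raises the rank by one and keeps the degree.

A common factor of the new terms divides all the old ones, so simplicity is preserved. A subsum containing exactly one of the two new terms depends on $v$, so minimality is preserved.

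**The constructions.** Recall that $t=k-2$.

If $d<t$, glue $d$ copies of $I_0$ and split $t-d$ times. The result has $k$ terms, degree $d$ and rank $t+d\ge R(t,d)$.

If $2^mt\le d<2^{m+1}t$ for an integer $m\ge0$, put $b=\lfloor d/2^m\rfloor-t$, so that $0\le b<t$. Glue $b$ copies of $I_{m+1}$ and $t-b$ copies of $I_m$. The result has $k$ terms and degree $2^m(t+b)\le d$. Its rank is
$$(m+2)t+b=(m+1)t+\lfloor d/2^m\rfloor\ge R(t,d).$$

These constructions work for all $d$ in characteristic 2, and for $d<4t$ over every field. If $d\ge4t$, gluing $t$ copies of $I_2$ gives rank $4t$ over every field. Since $R(t,4t)\le4t$, this proves (a) and (b).

For (c), glue $t$ copies of the characteristic-$p$ identity with $n=\lfloor\log_p(d/t)\rfloor$. ∎

**Remark.** The bound $2(k-2)$ on the nucleus is also sharp. Take a real identity of rank $4(k-2)$, and any subspace $K$ that matches its terms and satisfies Theorem 4(3). Proposition 7 and Theorem BE give $\dim V/K\le2(k-2)$, so $\dim K\ge2(k-2)$.

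The exact constants remain open in two cases. Over $\mathbb C$, the maximum rank lies between $4(k-2)$ and $7(k-2)-1$, and the conjecture of Geelen and Kroeker would lower the upper bound to $5(k-2)$. In odd characteristic $p$, the two bounds in Theorem 2(c) differ asymptotically by a factor of $\log_2p$.
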